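# The worst-case distortion of embeddings into $\mathbb R^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-point metric space embeds into $\mathbb R^3$ with distortion $n^{1/2+o(1)}$, and more generally into $\mathbb R^{2k-1}$ with distortion $n^{1/k+o(1)}$. This matches Matoušek's 1990 lower bound and determines the exponent of the worst-case distortion in every fixed dimension. The method also gives the optimal target dimension in Assouad's embedding theorem for snowflake exponents close to 1.

## 1. Introduction

Let $c_d(n)$ be the supremum, over all $n$-point metric spaces, of the least distortion of an embedding into Euclidean $\mathbb R^d$. For fixed $d$, Matoušek [M] proved
$$\Omega\big(n^{1/\lceil d/2\rceil}\big)\le c_d(n)\le O\big(n^{2/d}\log^{3/2}n\big),\tag{1}$$
and $c_1(n),c_2(n)=\Theta(n)$. The exponents in (1) agree for even $d$ but differ for every odd $d\ge3$. In $\mathbb R^3$ they are $1/2$ and $2/3$. To my knowledge neither exponent has been improved since; see the account in [MS].

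Better bounds are known for special metrics: $O(n^{1/(d-1)})$ for trees [G] and $O(n^{1/d})$ for ultrametrics [BCIS]. De Berg, Onak and Sidiropoulos [BOS] embed ultrametrics with near-optimal distortion by allocating volume to a hierarchy of clusters. We develop a form of volume allocation that applies to arbitrary metrics, and use it to close the gap in (1).

**Theorem 1.** For every integer $k\ge1$ and every $\varepsilon>0$, every $n$-point metric space embeds into $\mathbb R^{2k-1}$ with distortion at most $C(k,\varepsilon)\,n^{1/k+\varepsilon}$. Consequently, for every fixed $d$,
$$c_d(n)=n^{1/\lceil d/2\rceil+o(1)}.$$

Our second result concerns infinite spaces. Assouad [A] proved that if $(X,\rho)$ has finite Assouad dimension $\dim_AX$, then each snowflake $(X,\rho^\alpha)$, $0<\alpha<1$, has a bi-Lipschitz embedding into some $\mathbb R^d$. Naor and Neiman [NN] showed that for $\alpha>1/2$ one can take $d=O(\log\lambda)$, where $\lambda$ is the doubling constant. For ultrametrics, $d>\dim_AX$ suffices [LM]. We prove a bi-Lipschitz analogue of the Menger–Nöbeling theorem. Here $\dim_N$ is the Nagata dimension, recalled in Section 2.

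**Theorem 2.** Let $(X,\rho)$ be a metric space with $\dim_AX\le a<\infty$, and let $0<\alpha<1$.

1. If $\dim_NX\le j$, $d\ge 2j+1$ and $d>j+a/\alpha$, then $(X,\rho^\alpha)$ has a bi-Lipschitz embedding into $\mathbb R^d$.
2. In particular, $d=2\lfloor a\rfloor+1$ suffices whenever $\alpha>a/(\lfloor a\rfloor+1)$. For every $a\ge 0$, this dimension is the best possible.

We also extend the bound for trees to minor-closed families.

**Theorem 3.** Fix a graph $H$ and an integer $d\geq5$. The shortest-path metric of every weighted $H$-minor-free graph on $n$ vertices embeds into $\mathbb R^d$ with distortion $n^{1/(d-2)+o(1)}$. For graphs of bounded treewidth and fixed $d\ge3$, distortion $n^{1/(d-1)+o(1)}$ suffices.

### Method

The upper bound in (1) comes from a random projection and a union bound over $n^2$ pairs. We replace this by three steps, proved in reverse order.

- **Section 6.** We shrink the metric until it has Nagata dimension at most $k-1$. The shrinking factor on a ball with $\mu$ points is at most about $\mu^{1/k}$.
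- **Section 5.** We construct partitions at all scales whose classes multiply more slowly than cubes in $\mathbb R^k$. This costs about $(n/\mu)^{1/k}$, so the two losses multiply to $n^{1/k}$.
- **Sections 3–4.** We realize such partitions in $\mathbb R^{2k-1}$. There, disjoint $(k-1)$-simplices generically miss each other, and each has $k$ transverse directions in which to spread.

Several ingredients are borrowed. Perturbing twice, first to bound overlap and then to remove it, comes from the thick embeddings of Gromov and Guth [GG], which extend work of Kolmogorov and Barzdin. The local lemma is used for snowflake embeddings in [NN]. Section 6 uses tuple counting in the spirit of Feige [F], and a chain metric related to the Lipschitz light maps of Cheeger and Kleiner [CK].

## 2. Definitions

Each space $\mathbb R^m$ carries the maximum norm $\|\cdot\|$, which affects only constants. Balls are closed and logarithms are binary. The letter $C$ denotes constants that may change from line to line. They depend on the fixed parameters of the statement being proved, and never on $n$ or on a scale.

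A *$t$-chain* is a finite sequence whose consecutive points are at distance at most $t$. A metric space is *$(j,\gamma)$-Nagata* if, for every $t>0$, it can be coloured with $j+1$ colours so that every monochromatic $t$-chain has diameter at most $\gamma t$. The least $j$ for which some $\gamma$ works is $\dim_NX$ [LS, Proposition 2.5].

The Assouad dimension is the infimum of the numbers $b$ for which $r$-separated subsets of balls of radius $R\geq r$ have $O((R/r)^b)$ points. A space is *$\lambda$-doubling* if every ball can be covered by $\lambda$ balls of half the radius.

Let $\mathcal P$ be a partition of a finite metric space $(X,\rho)$.

- $\mathcal P$ is *$(t,\Delta)$-sparse* if the closed $t$-neighbourhood of each class meets at most $\Delta$ classes.
- Two points are *$(\mathcal P,t)$-linked* if some class is within distance $t$ of both.

Applying sparseness twice gives:
$$\text{the points linked to a given point lie in at most }\Delta^2\text{ classes.}\tag{2}$$

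In Sections 3–5, $j\ge0$ and $d\ge2j+1$ are fixed integers.

## 3. A perturbation lemma

**Lemma 4.** Let $T\ge2$ be an integer and put $\kappa=d-j-d/T$, so that $\kappa\ge1/2$. Let $(X,\rho)$ be finite and $(j,\gamma)$-Nagata, and let $\mathcal P$ be $(t,\Delta)$-sparse. Let $f:X\to\mathbb R^d$ be $L$-Lipschitz and let $0<\delta\le Lt$. Suppose that the preimage of every set of diameter at most $\delta$ meets at most $N$ classes.

Then there is a $CL$-Lipschitz map $f':X\to\mathbb R^d$ such that:

- $\|f'(x)-f(x)\|\le\delta/16$ for all $x$;
- among any $T$ points whose $f'$-images have diameter at most $\delta/(CN^{1/\kappa})$, some two are $(\mathcal P,t)$-linked.

Here $C=C(d,\gamma,\Delta,T)\geq 1$. In particular, the Lipschitz bound does not depend on $N$.

*Proof.* Put $\eta=\delta/100$ and $\tau=\eta/L\le t/100$.

**A partition of unity.** Take a Nagata colouring at scale $\tau'=\tau/(\gamma+1)$. Let $U$ range over the $\tau'$-chain components of the colour classes, and choose $z_U\in U$. Define
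$$\psi_U(x)=\max\{0,\,1-2\rho(x,U)/\tau'\},\qquad \varphi_U=\psi_U\Big/\sum_V\psi_V.$$
At each point at most one $\psi_U$ of each colour is nonzero, and $\sum_V\psi_V\ge1$. Hence at most $j+1$ of the $\varphi_U$ are nonzero at any point, and
$$\sum_U|\varphi_U(x)-\varphi_U(y)|\le C\rho(x,y)/\tau .$$
Moreover, $\varphi_U(x)>0$ implies $\rho(x,z_U)\le\tau$.

**The random map.** Give $U$ the *label* $v(U)=(P,q)$, where $P\in\mathcal P$ contains $z_U$ and $q$ is a point of $\eta\mathbb Z^d$ nearest to $f(z_U)$. Call $q$ the *site* of the label. Different sets $U$ may share a label.

For each label $v=(P,q)$, independently choose $Y_v$ uniformly in $q+[-\eta,\eta]^d$. Set
$$f'(x)=\sum_U\varphi_U(x)\,Y_{v(U)}.$$
Call $S(x)=\{v(U):\varphi_U(x)>0\}$ the *face* of $x$. It has between $1$ and $j+1$ elements. For $v=(P,q)\in S(x)$,
$$\rho(x,P)\le\tau,\qquad \|q-f(x)\|\le 2\eta,\qquad\|Y_v-f(x)\|\le3\eta.\tag{3}$$
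Thus $\|f'(x)-f(x)\|\le3\eta\le\delta/16$. Also, points whose faces intersect are linked.

If $\rho(x,y)>\tau$, then $\|f'(x)-f'(y)\|\le L\rho(x,y)+6\eta\le7L\rho(x,y)$. If $\rho(x,y)\le\tau$, write
$$f'(x)-f'(y)=\sum_U\big(\varphi_U(x)-\varphi_U(y)\big)\big(Y_{v(U)}-f(x)\big).$$
In each nonzero term the second factor has norm at most $4\eta$. So $f'$ is $CL$-Lipschitz for every outcome.

**Bad events.** Let $0<h\le1$. For $q\in\eta\mathbb Z^d$, let $E_q$ be the event that there are points $x_1,\dots,x_T$ with pairwise disjoint faces such that
$$\|f'(x_1)-q\|\le\eta/2,\qquad \|f'(x_i)-f'(x_1)\|\le h\eta\quad(1\le i\le T).$$
It suffices to avoid all the $E_q$ for some $h\ge N^{-1/\kappa}/C$.

Only points $x$ with $\|f(x)-q\|\le5\eta$ can take part in $E_q$. Let $\mathcal F_q$ be the set of their faces. All labels in these faces have sites within $7\eta$ of $q$. Therefore $E_q$ is independent of the family of all $E_{q'}$ with $\|q-q'\|>14\eta$.

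We claim that $|\mathcal F_q|\le CN$. There are at most $15^d$ relevant sites, and each carries at most $N$ labels by the hypothesis on $f$. Once one label $(P,q')$ of a face is fixed, every other label has its class within $2\tau\le t$ of $P$. This leaves at most $15^d\Delta$ choices for each other label, which proves the claim.

Next, for a fixed face $S$ and a fixed $w\in\mathbb R^d$,
$$\Pr\big[\operatorname{dist}(w,\operatorname{conv}\{Y_v:v\in S\})\le2h\eta\big]\le Ch^{d-j}.\tag{4}$$
To see this, choose at most $Ch^{-j}$ probability vectors on $S$ that approximate every probability vector within $h$ in $\ell_1$. By (3), the event in (4) implies $\|\sum_v p_vY_v-w\|\le5h\eta$ for one of these vectors $p$. Some coordinate $p_v$ is at least $1/(j+1)$. Conditioning on all variables except that $Y_v$ bounds the probability for this $p$ by $(5(j+1)h)^d$. This proves (4).

Finally, take an $h\eta$-net of $q+[-\eta/2,\eta/2]^d$ with at most $Ch^{-d}$ points. If $E_q$ occurs, then the event in (4) occurs for one net point and $T$ pairwise disjoint faces in $\mathcal F_q$. Disjoint faces involve independent variables, so
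$$\Pr[E_q]\le Ch^{-d}\,(CNh^{d-j})^T\le C(Nh^\kappa)^T.$$
For $h=N^{-1/\kappa}/C'$ with $C'$ large, this is at most $1/(e\cdot29^d)$. Only finitely many $E_q$ are nonempty. By the Lovász local lemma, some outcome avoids them all. ∎

## 4. From partitions to embeddings

**Proposition 5.** Fix $\gamma$, $\Delta$, $0<\alpha<1$ and $0<s<d-j$. There is $K_0$ such that the following holds for every $K\ge K_0$.

Put $\delta_i=K^{-i}$ and $t_i=\delta_i^{1/\alpha}$ for $i\in\mathbb Z$. Let $(X,\rho)$ be finite and $(j,\gamma)$-Nagata. Let $\mathcal P_i$ be $(t_i,\Delta)$-sparse partitions such that each class of $\mathcal P_i$ meets at most $K^s$ classes of $\mathcal P_{i+1}$. Then there is $f:X\to\mathbb R^d$ such that, for all $x,y$ and $i$:

- $\|f(x)-f(y)\|\le2K^2\rho(x,y)^\alpha$;
- if $x,y$ are not $(\mathcal P_i,t_i)$-linked, then $\|f(x)-f(y)\|>\delta_i/2$.

*Proof.* Put $L_i=\delta_i/t_{i+1}$. We construct maps $f_i$ with three properties:

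- (a) $f_i$ is $L_i$-Lipschitz;
- (b) if $\|f_i(x)-f_i(y)\|\le\delta_i$, then $x,y$ are $(\mathcal P_i,t_i)$-linked;
- (c) $\|f_{i+1}(x)-f_i(x)\|\le\delta_i/8$ for all $x$.

Choose $i_0$ with $t_{i_0}\ge\operatorname{diam}X$, and let $f_i=0$ for $i\le i_0$. Fix $T\geq2$ so large that $\kappa=d-j-d/T>s$.

Suppose $f_i$ is given, with $i\ge i_0$. By (b) and (2), the preimage of a set of diameter at most $\delta_i$ meets at most $\Delta^2$ classes of $\mathcal P_i$. It therefore meets at most $N=\Delta^2K^s$ classes of $\mathcal P_{i+1}$.

Apply Lemma 4 to $f_i$ and $\mathcal P_{i+1}$, with $\delta=\delta_i=L_it_{i+1}$. We obtain a $CL_i$-Lipschitz map $f'$. Put $\delta'=\delta_i/(CN^{1/\kappa})$. In the $f'$-preimage of a set of diameter at most $\delta'$, a maximal family of pairwise unlinked points has fewer than $T$ members. By (2), this preimage meets at most $T\Delta^2$ classes of $\mathcal P_{i+1}$.

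Apply Lemma 4 again, to $f'$, $\mathcal P_{i+1}$ and $\delta'$, with $2$ in place of $T$ and the constant $T\Delta^2$ in place of $N$. Call the result $f_{i+1}$. Property (c) holds. For a constant $C_1$ independent of $K$ and $i$, the map $f_{i+1}$ is $C_1L_i$-Lipschitz, and points whose images are within $\delta_i/(C_1K^{s/\kappa})$ are $(\mathcal P_{i+1},t_{i+1})$-linked.

Since $L_{i+1}/L_i=K^{1/\alpha-1}$, properties (a) and (b) hold for $i+1$ provided that
$$K^{1/\alpha-1}\ge C_1\qquad\text{and}\qquad K^{1-s/\kappa}\ge C_1.$$
These conditions, together with $K\ge2$, determine $K_0$.

By (c), the $f_i$ converge to a map $f$ with $\|f(x)-f_i(x)\|\le\delta_i/4$. The second conclusion follows from (b). For the first, let $x\neq y$ and choose $i$ with $t_{i+2}<\rho(x,y)\le t_{i+1}$. Then
$$\|f(x)-f(y)\|\le L_it_{i+1}+\delta_i/2\le2\delta_i\le2K^2\rho(x,y)^\alpha.\qquad∎$$

**Proof of Theorem 2.** For part 1, choose $b>a$ and $s$ with $b/\alpha<s<d-j$. Consider first a finite subset of $X$. Let $\mathcal P_i$ be its Voronoi partition with respect to a maximal $t_i$-separated subset.

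By the definition of Assouad dimension, $\mathcal P_i$ is $(t_i,\Delta)$-sparse, and each of its classes meets at most $CK^{b/\alpha}$ classes of $\mathcal P_{i+1}$. Here $\Delta$ and $C$ depend on neither $K$ nor the finite subset. So Proposition 5 applies with one fixed large $K$.

Linked points satisfy $\rho(x,y)\le4t_i$. For $x\ne y$, choosing $i$ with $4t_i<\rho(x,y)\le4t_{i-1}$ gives
$$\frac{\rho(x,y)^\alpha}{8K}\le\|f(x)-f(y)\|\le2K^2\rho(x,y)^\alpha.$$
Normalize these maps to vanish at a fixed base point. Tychonoff's theorem then gives a map on all of $X$ with the same bounds.

For part 2, Le Donne and Rajala [LR, Theorem 1.1] proved $\dim_NX\le\dim_AX$, so we may take $j=\lfloor a\rfloor$. For optimality, the $j$-skeleton of the $(2j+2)$-simplex has Assouad dimension $j\le a$. By the van Kampen–Flores theorem, it has no topological embedding into $\mathbb R^{2j}$. ∎

## 5. Allocating volume

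We now work with two metrics. The embedding will be bounded above in terms of a metric $\rho$ of small Nagata dimension, and below in terms of a doubling metric $\sigma$. From here on, $B(x,r)$ denotes a $\sigma$-ball and
$$\mu(x,r)=|B(x,r)|.$$

**Proposition 6.** Fix $\gamma$, $\lambda$ and $0<\alpha<1$. Put $k=d-j$ and $p=1/(\alpha^2k)$. Let $X$ have $n\ge2$ points and carry a $(j,\gamma)$-Nagata metric $\rho$ and a $\lambda$-doubling metric $\sigma$. Suppose that, for some $A\ge1$,
$$r\le A\,\rho(x,y)\,\mu(x,r)^{1/k}\qquad\text{whenever }0<r\le\sigma(x,y).\tag{5}$$
Then there is $f:X\to\mathbb R^d$ with
$$\frac{\sigma(x,y)^\alpha}{CA\,n^{p}(\log n)^C}\le\|f(x)-f(y)\|\le\rho(x,y)^\alpha,$$
where $C=C(d,\gamma,\lambda,\alpha)$.

*Proof.* Define the *width* allotted to $B(x,r)$ by
$$w(x,r)=\sup_{0<u\le r}\ u^\alpha r^{1-\alpha}\left(\frac{\mu(x,r)}{\mu(x,u)}\right)^{p}.$$
Informally, this is the side of a $k$-dimensional cube with room for $\mu(x,r)/\mu(x,u)$ balls of radius $u$, for every $u$. From the definition, $r\le w(x,r)\le n^pr$, and
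$$w(x,r)\ge\Big(\frac r{r'}\Big)^{1-\alpha}\left(\frac{\mu(x,r)}{\mu(x,r')}\right)^p w(x,r')\qquad(0<r'\le r).\tag{6}$$

Put $\Lambda=A(2n^p)^{1/\alpha}$. For $t>0$, let $r_t(x)$ be the largest $r\in\{2^i:i\in\mathbb Z\}$ with $w(x,r)\le\Lambda t$. Then
$$\Lambda t/(2n^p)<r_t(x)\le\Lambda t.\tag{7}$$

**Claim.** If $\rho(x,y)\le t$, then $\sigma(x,y)\le r_t(x)$ and $r_t(y)\le Cr_t(x)$.

Put $r=2r_t(x)\le2\Lambda t$. By maximality, some $u\in(0,r]$ satisfies
$$u^\alpha r^{1-\alpha}\big(\mu(x,r)/\mu(x,u)\big)^p>\Lambda t.\tag{8}$$
Suppose that $u\le2\sigma(x,y)$. Then (5), applied at radius $u/2$, gives $u\le2At\,\mu(x,u)^{1/k}$. Since $\alpha/k\le p$, the left side of (8) is at most
$$(2At)^\alpha(2\Lambda t)^{1-\alpha}n^p=\Lambda t,$$
a contradiction. Hence $\sigma(x,y)<u/2\le r_t(x)$.

It follows that $B(y,u/2)\subseteq B(x,u)$ and $B(x,r)\subseteq B(y,2r)$. So (8) gives $w(y,2r)>\Lambda t/2$. By (6), $w(y,2^{1+1/(1-\alpha)}r)>\Lambda t$. Since $w(y,\cdot)$ is increasing, the claim follows.

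**The partition $\mathcal P(t)$.** For each power of two $r$, choose a maximal subset of $\{x:r_t(x)=r\}$ with pairwise $\sigma$-distances greater than $r/8$. Assign every point of $\{x:r_t(x)=r\}$ to a $\sigma$-nearest point of this subset. The resulting sets are the classes of *rank* $r$.

A class of rank $r$ has $\sigma$-diameter at most $r/4$. By doubling, a $\sigma$-ball of radius $O(r)$ meets $O(1)$ classes of rank $r$.

Let $P$ be a class of rank $r$, and suppose $\rho(y,P)\le t$. The claim, used in both directions, gives $\sigma(y,P)\le r$ and $r/C\le r_t(y)\le Cr$. Thus $\mathcal P(t)$ is $(t,\Delta)$-sparse with respect to $\rho$, with $\Delta=\Delta(\lambda,\alpha)$. Together with (7), the same bounds show that
$$x,y\text{ are }(\mathcal P(t),t)\text{-linked}\quad\Longrightarrow\quad\sigma(x,y)\le3\Lambda t.\tag{9}$$

**Growth.** Let $t'<t$, and let $P\in\mathcal P(t)$ have rank $r$. We show that
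$$P\text{ meets at most }C(t/t')^{1/p}\log n\text{ classes of }\mathcal P(t').\tag{10}$$
By (7), only $O(\log n)$ ranks occur in $\mathcal P(t')$. Fix one such rank $r'$. Choose a maximal family $x_1,\dots,x_N$ in $\{x\in P:r_{t'}(x)=r'\}$ with pairwise $\sigma$-distances greater than $4r'$. Then $P$ meets at most $CN$ classes of rank $r'$, so it suffices to prove $N\le(t/t')^{1/p}$.

We may assume $N\ge2$, and then $4r'<r/4$. Number the points so that $\mu(x_1,2r')$ is smallest. The balls $B(x_i,2r')$ are disjoint and lie in $B(x_1,r)$. By (6) and the definitions of $r_t$ and $r_{t'}$,
$$N\le\frac{\mu(x_1,r)}{\mu(x_1,2r')}\le\left(\frac{w(x_1,r)}{w(x_1,2r')}\right)^{1/p}\le\Big(\frac t{t'}\Big)^{1/p}.$$
This proves (10).

**The embedding.** Put $s=(1+\alpha)k/2<k$ and $\mathcal P_i=\mathcal P(t_i)$, where $t_i=K^{-i/\alpha}$. By (10), each class of $\mathcal P_i$ meets at most $CK^{\alpha k}\log n$ classes of $\mathcal P_{i+1}$. This is at most $K^s$ for some $K$ with $K_0\le K\le C(\log n)^C$.

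Let $f$ be the map from Proposition 5. For $x\ne y$, choose $i$ with $3\Lambda t_i<\sigma(x,y)\le3\Lambda t_{i-1}$. By (9),
$$\|f(x)-f(y)\|>\frac{\delta_i}2\ge\frac{\sigma(x,y)^\alpha}{2K(3\Lambda)^\alpha}.$$
Since $\Lambda^\alpha\le2An^p$, the map $f/(2K^2)$ has the required bounds. ∎

## 6. Lowering the Nagata dimension

**Proposition 7.** Fix integers $k,m\ge1$ and $M\ge2$, and fix $0<\alpha<1$. Let $X\subset\mathbb R^m$ have $n\geq 2$ points, and put $\sigma(x,y)=\|x-y\|^\alpha$. There is a $(k-1,2k+2)$-Nagata metric $\rho\le\sigma$ on $X$ that satisfies (5) with $A=Cn^{3/M}$.

*Proof.* We first construct an auxiliary map $g:X\to\mathbb R^{k-1}$. For $k=1$ it is constant, and the estimates for it below are trivial.

**A random map.** Put $b(u)=\max\{0,1-\|u\|\}$ on $\mathbb R^m$. Let $I$ be the finite set of integers $l$ with
$$\tfrac14\min_{x\ne y}\|x-y\|\le2^l\le\max_{x,y}\|x-y\|.$$
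Take independent uniform vectors $\xi_{l,z}\in[-1,1]^{k-1}$ and define
$$g(x)=\frac1{C_0}\sum_{l\in I}2^{l\alpha}\sum_{z\in\mathbb Z^m}b(2^{-l}x-z)\,\xi_{l,z}.$$
At most $2^m$ bumps of each level are nonzero at a given point. Hence
$$\|g(x)-g(y)\|\le\frac{2^{m+1}}{C_0}\sum_{l\in\mathbb Z}2^{l\alpha}\min\{1,2^{-l}\|x-y\|\}\le\sigma(x,y)$$
for a suitable $C_0=C_0(m,\alpha)$.

If $x_1,\dots,x_M$ have pairwise $\sigma$-distances at least $u>0$, then
$$\Pr\big[\operatorname{diam}\{g(x_1),\dots,g(x_M)\}\le\delta\big]\le(C\delta/u)^{(k-1)(M-1)}.\tag{11}$$
Indeed, choose $l\in I$ with $2^{l+1}\le\min_{i\ne i'}\|x_i-x_{i'}\|<2^{l+2}$. Let $z_i$ be a lattice point nearest to $2^{-l}x_i$. The bump indexed by $(l,z_i)$ is at least $1/2$ at $x_i$ and vanishes at the other points of the tuple. Condition on all coefficients except the $\xi_{l,z_i}$. The $g(x_i)$ are then independent and uniform in cubes of side at least $u/(4C_0)$, which gives (11).

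Let $x\in X$, let $r$ be a nonzero value of $\sigma(x,\cdot)$, and let $\nu\in\{1,\dots,n\}$. Let $Z(x,r,\nu)$ count the $M$-tuples in $B(x,r)$ whose pairwise $\sigma$-distances are at least $r/(2M)$ and whose $g$-images have diameter at most $r/\nu$. There are at most $n^3$ such triples $(x,r,\nu)$. By (11), Markov's inequality and a union bound, with probability at least $1/2$ they all satisfy
$$Z(x,r,\nu)\le Cn^3\,\mu(x,r)^M\,\nu^{-(k-1)(M-1)}.\tag{12}$$
Fix such a map $g$.

**The metric.** Let $\rho(x,y)$ be the least $\delta$ for which $x$ and $y$ are joined by a $\delta$-chain of $(X,\sigma)$ whose $g$-image has diameter at most $\delta$. Concatenating chains proves the triangle inequality. Since $X$ is finite, $\rho$ is a metric, and
$$\|g(x)-g(y)\|\le\rho(x,y)\le\sigma(x,y).$$

**The Nagata property.** Fix $t>0$. Give each point of $\mathbb R^{k-1}$ a colour $c\in\{0,\dots,k-1\}$ such that all its coordinates are at distance at least $t$ from $2t(c+k\mathbb Z)$. This is possible because each of the $k-1$ coordinates excludes at most one colour. A monochromatic $t$-chain cannot cross the excluded slabs, so its diameter is at most $2kt$.

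Pull this colouring back by $g$. A monochromatic $t$-chain of $(X,\rho)$ has a $g$-image of diameter at most $2kt$. Replace each of its steps by a chain realizing $\rho$. The result is a $t$-chain of $(X,\sigma)$ whose $g$-image has diameter at most $(2k+2)t$. So the original chain has $\rho$-diameter at most $(2k+2)t$.

**Proof of (5).** Let $0<r\le\sigma(x,y)$ and $\delta=\rho(x,y)$. Take a chain $\Gamma$ realizing $\rho(x,y)$ without repeated points. In particular, $r\le n\delta$. We may assume $r>8M\delta$, since otherwise (5) holds with $A=8M$.

Along $\Gamma$, the function $\sigma(x,\cdot)$ goes from $0$ to at least $r$ in steps of size at most $\delta$. It therefore takes a value in every interval $(v,v+\delta]\subseteq(0,r]$.

Let $r'$ be the largest value of $\sigma(x,\cdot)$ on $X$ that is at most $r$, and put $\nu=\lfloor r'/\delta\rfloor$. Then $r'\ge r/2$, and
$$4M\le\nu\le n,\qquad \delta\le r'/\nu,\qquad r/\delta\le4\nu.$$
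For each $i=1,\dots,M$, at least $\lfloor\nu/(2M)\rfloor\ge\nu/(4M)$ points $z\in\Gamma$ satisfy
$$\frac{(2i-1)r'}{2M}<\sigma(x,z)\le\frac{2i\,r'}{2M}.$$
Choosing one such point for each $i$ gives a tuple counted by $Z(x,r',\nu)$. By (12),
$$\Big(\frac{\nu}{4M}\Big)^M\le Cn^3\,\mu(x,r)^M\,\nu^{-(k-1)(M-1)}.$$
Thus
$$\nu^{kM}\le Cn^3\nu^{k-1}\mu(x,r)^M\le Cn^{3k}\mu(x,r)^M.$$
Therefore $r/\delta\le4\nu\le Cn^{3/M}\mu(x,r)^{1/k}$, which is (5). ∎

## 7. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Let $(X,D)$ have $n\ge2$ points. Fix $0<\alpha<1$ and an integer $m\ge3$. Define a metric
$$D_1(x,y)=\min\sum_iD(x_i,x_{i+1})^{1/\alpha^2},$$
where the minimum is over all sequences from $x$ to $y$. A minimizing sequence can be taken with fewer than $n$ steps, so Hölder's inequality gives
$$D_1^{\alpha^2}\le D\le n^{1-\alpha^2}D_1^{\alpha^2}.\tag{13}$$
By the upper bound in (1), we can identify $X$ with a subset of $\mathbb R^m$ so that
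$$\|x-y\|\le D_1(x,y)\le Cn^{3/m}\|x-y\|.$$
The metric $\sigma(x,y)=\|x-y\|^\alpha$ is $\lambda$-doubling with $\lambda=\lambda(m,\alpha)$, and
$$\sigma^\alpha\le D\le Cn^{1-\alpha^2+3/m}\,\sigma^\alpha.\tag{14}$$

Proposition 7 with $M=m$ gives a $(k-1,2k+2)$-Nagata metric $\rho\le\sigma$ that satisfies (5) with $A=Cn^{3/m}$. Apply Proposition 6 with $j=k-1$ and $d=2k-1$. These values satisfy $d\ge2j+1$ and $d-j=k$.

By (14), the resulting map is $1$-Lipschitz for $D$ and has distortion at most
$$C(\log n)^C\;n^{\frac1{\alpha^2k}+(1-\alpha^2)+\frac6m}.$$
For $\alpha$ close enough to $1$ and $m$ large enough, this is at most $C(k,\varepsilon)n^{1/k+\varepsilon}$. The formula for $c_d(n)$ follows from the lower bound in (1) and the inclusion $\mathbb R^{2k-1}\subset\mathbb R^{2k}$. ∎

**Proof of Theorem 3.** Liu [L, Theorems 1.3 and 1.4], and independently Distel, proved that weighted $H$-minor-free graphs are $(2,\gamma_H)$-Nagata, and are $(1,\gamma_H)$-Nagata when $H$ is planar. The second case includes every class of bounded treewidth. Put $j=2$ or $j=1$ accordingly, so that $d\ge 2j+1$.

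Let $D$ be the given graph metric. Let $D_1$ be the metric of the same graph after raising every edge length to the power $1/\alpha^2$. Then (13) holds, and we define $\sigma$ as above, so that (14) holds too.

The metric $\rho=D_1^\alpha$ is $(j,\gamma_H^\alpha)$-Nagata. Since $\sigma\le\rho$, condition (5) holds with $A=1$. Since $\rho^\alpha\le D$, Proposition 6 gives distortion at most
$$C(\log n)^C\;n^{\frac1{\alpha^2(d-j)}+(1-\alpha^2)+\frac3m}.$$
Now take $\alpha$ close to $1$ and $m$ large. ∎

The proof does not decide whether the factor $n^{o(1)}$ in Theorem 1 can be replaced by a power of $\log n$ in odd dimensions.
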